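\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\R^n}
\newcommand{\Kn}{{\mathcal K}^n}
\newcommand{\Pn}{{\mathcal P}^n}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\sln}{\operatorname{SL}(n)}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{Baire-One Valuations on Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every $\sln$ and translation invariant valuation on convex bodies in $\Rn$ that is a pointwise limit of continuous functionals is shown to be a linear combination of Euler characteristic, volume and affine surface area. This settles a problem raised by Ludwig. The statement fails for Baire class two.
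\bigskip
\end{abstract}

Let $n\ge 2$ and let $\Kn$ be the space of convex bodies (non-empty, compact, convex sets) in $\Rn$ with the Hausdorff metric. The \emph{affine surface area} of a convex body $K$ with interior points is
$$\Omega(K)=\int_{\partial K}\kappa(K,x)^{\frac1{n+1}}\d\cH^{n-1}(x),$$
where $\kappa(K,\cdot)$ is the generalized Gaussian curvature and $\cH^{n-1}$ is Hausdorff measure. On lower dimensional bodies, $\Omega$ is zero. The notion is classical for smooth bodies and was extended to all of $\Kn$ by Leichtwei\ss\ \cite{Leichtweiss}, Lutwak \cite{Lutwak} and Sch\"utt and Werner \cite{SW}. It is invariant under translations and under $\sln$, and it is a valuation \cite{Schuett}. Here, $\oZ:\Kn\to\R$ is a \emph{valuation} if
$$\oZ(K\cup L)+\oZ(K\cap L)=\oZ(K)+\oZ(L)$$
whenever $K,L,K\cup L\in\Kn$. Since $\Omega$ vanishes on polytopes, it is not continuous, but Lutwak \cite{Lutwak} proved that it is upper semicontinuous.

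By a theorem of Blaschke \cite{Blaschke}, the continuous, $\sln$ and translation invariant valuations are spanned by the Euler characteristic $V_0\equiv1$ and the volume $V_n$. Ludwig and Reitzner \cite{LR99} showed that the upper semicontinuous ones are the functionals $c_0V_0+c_nV_n+c\,\Omega$ with $c\ge0$ (see \cite{Ludwig99} for $n=2$). Centro-affine counterparts were obtained in \cite{LR10,HP14}. On polytopes, semicontinuity can be weakened or omitted \cite{HP16,LR17,Knoerr}, but polytopes carry no information on $\Omega$. See \cite{Baeta,ITV} for further recent work on valuations that are not continuous.

In discrete and stochastic geometry, affine surface area typically arises as a limit, for example of normalized errors of approximation. A limit of continuous functionals need not be semicontinuous. In her survey \cite[Section 2.2]{Ludwig:survey}, Ludwig raised the problem of replacing upper semicontinuity in the theorem of \cite{LR99} by the assumption that the valuation is Baire-one. To the best of our knowledge, this has remained open in every dimension. The present paper solves the problem.

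\begin{Theorem}\label{main}
A functional $\oZ:\Kn\to\R$ is a Baire-one, $\sln$ and translation invariant valuation if and only if there are $c_0,c_n,c\in\R$ such that
$$\oZ(K)=c_0V_0(K)+c_nV_n(K)+c\,\Omega(K)$$
for every $K\in\Kn$.
\end{Theorem}

\noindent
Here, a functional is \emph{Baire-one} if it is the pointwise limit of a sequence of continuous functionals on $\Kn$. These are not required to be valuations or to be invariant. Semicontinuous functionals are Baire-one, and approximating a ball by polytopes shows that $c\ge0$ in the upper semicontinuous case. Thus Theorem~\ref{main} contains the theorem of \cite{LR99}, which is not used in the proof.

The first half of the proof requires less regularity. It shows that affine surface area dominates all the valuations in question.

\begin{Theorem}\label{bounded}
If an $\sln$ and translation invariant valuation $\oZ:\Kn\to\R$ is bounded on some non-empty open set, then there are $c_0,c_n\in\R$ and $c\ge0$ such that
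$$|\oZ(K)-c_0V_0(K)-c_nV_n(K)|\le c\,\Omega(K)$$
for every $K\in\Kn$.
\end{Theorem}

Our last result shows that Theorem \ref{main} is optimal in the Baire hierarchy. For $v>0$, let $\cE_v$ be the set of all ellipsoids of volume $v$ in $\Rn$, with arbitrary centers, and set
$$\oZ_v(K)=\sum_{E\in\cE_v}\ \int_{\partial E\cap\partial K}\kappa(E,x)^{\frac1{n+1}}\d\cH^{n-1}(x).$$

\begin{Theorem}\label{two}
For $v>0$, the functional $\oZ_v$ is a Baire-two, $\sln$ and translation invariant valuation on $\Kn$ with $0\le\oZ_v\le\Omega$. The valuations $V_0$, $V_n$, $\Omega$ and $\oZ_v$, $v>0$, are linearly independent.
\end{Theorem}

\noindent
Here, \emph{Baire-two} means a pointwise limit of Baire-one functionals.

The first part of our proof resembles the method by which Colesanti, Ludwig and Mussnig \cite{CLM:Minkowski} classified Minkowski valuations on convex functions (see also \cite{CLM:real,Ludwig:Sobolev}). They reduce a valuation to its values on cone functions and record these values in a growth function of one real variable. They then control this function by cutting a cone and applying the valuation property to translated cones. Without continuity, polyhedral cones no longer determine a valuation. We consider all convex functions that agree with a simplicial cone function away from the apex, and define the cone growth function as a supremum over them. It bounds the valuation on every convex body (Lemma \ref{reduction}), and inserting translated cones into a fixed cone bounds its growth (Lemma \ref{growth}).

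The economic cap covering theorem of B\'ar\'any and Larman \cite{BL} then gives Theorem \ref{bounded}, and with it a density of $\oZ$ with respect to affine surface area. A category argument shows that this density is constant. The device of placing many affine copies of a small piece of boundary on a fixed convex surface goes back to \cite{Ludwig99,LR99}.

\section{Preliminaries}

This section fixes notation and states the results on convex bodies that will be needed. Our general reference is Schneider's book \cite{Schneider}.

Throughout, we set
$$d=n-1,\qquad q=\frac{n-1}{n+1},$$
and we write points of $\Rn$ as $(y,t)$ with $y\in\R^d$ and $t\in\R$ when convenient. Let $B^k$ be the unit ball and $V_k$ the volume in $\R^k$. The Hausdorff metric is denoted by $\delta$, the set of convex polytopes by $\Pn$, and the indicator function of a set $A$ by $\one_A$. A map is \emph{equi-affine} if it is composed of a translation and an element of $\sln$, and \emph{invariant} always refers to these maps. A hyperplane $H$ bounds closed halfspaces $H^+$ and $H^-$. If $H$ meets $K\in\Kn$, then $K\cap H^+$ is a \emph{cap} of $K$ with \emph{base} $K\cap H$.

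The space $\Kn$ is complete. On a complete separable metric space, every real valued semicontinuous function is Baire-one, and every Baire-one function has a point of continuity (see \cite[Section 24]{Kechris}).

\subsection{Cone Functions and Tips}

Let $T\subset\R^d$ be a simplex with the origin in its interior. Its \emph{cone function} is $\ell_T(y)=\min\{t\ge0: y\in tT\}$. The set $\{(y,t):\ell_T(y)\le t\le1\}$ is an $n$-dimensional simplex with the distinguished facet $T\times\{1\}$.

Given an $n$-dimensional simplex $S$ with a distinguished facet $F$, we call $M\in\Kn$ a \emph{tip} in $S$ if
$$F\subseteq M\subseteq S.$$
For the simplex above, the tips are the sets $\{(y,t):u(y)\le t\le1\}$, where $u:\R^d\to\R$ is convex and agrees with $\ell_T$ outside $T$.

Two simplices of equal volume with distinguished facets are related by an equi-affine map that matches these facets; the orientation can be corrected by interchanging two vertices of the facet. Moreover, by moving the apex away from $F$, we see that a tip in $S$ is also a tip in a simplex of any prescribed larger volume.

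\subsection{Affine Surface Area}

Let $K\in\Kn$ have interior points. A point $x\in\partial K$ is \emph{normal} if, after a proper rigid motion taking $x$ to the origin, $K$ coincides near the origin with the epigraph of a convex function $u$ such that
\begin{equation}\label{normal}
u(y)=\tfrac12\,y\cdot Qy+o(|y|^2)
\end{equation}
for a symmetric matrix $Q$. Then $\kappa(K,x)=\det Q$. By Aleksandrov's theorem, $\cH^d$ almost all boundary points are normal. For Borel sets $\omega\subseteq\Rn$, put
$$\Omega(K,\omega)=\int_{\omega\cap\partial K}\kappa(K,x)^{\frac1{n+1}}\d\cH^d(x),$$
and let $\Omega(K,\cdot)=0$ if $K$ has no interior points.

If $K$ and $L$ have interior points, then
\begin{equation}\label{agree}
\kappa(K,x)=\kappa(L,x)\qquad\text{for $\cH^d$ almost all } x\in\partial K\cap\partial L.
\end{equation}
Indeed, at a density point of $\partial K\cap\partial L$ that is normal for both bodies, the two boundaries have the same tangent hyperplane and the same second order expansion over it. It follows from \eqref{agree} that $\Omega(K,\cdot)$ vanishes on hyperplanes and that
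\begin{equation}\label{local}
\Omega(K,P)=\Omega(K\cap P),\qquad \Omega(K\cap L,\cdot)\le\Omega(K,\cdot)+\Omega(L,\cdot)
\end{equation}
for $P\in\Pn$ and $K,L\in\Kn$. A finite Borel measure is determined by its values on polytopes. Hence the invariance of $\Omega$ gives $\Omega(\phi K,\phi\,\omega)=\Omega(K,\omega)$ for every equi-affine map $\phi$.

For $K$ with interior points and $\e>0$, the \emph{wet part} $K(\e)$ is the union of all caps of $K$ of volume at most $\e$. It contains $\partial K$. We require the following two results.

\begin{theorem}[\cite{SW}]\label{floating}
There is a constant $a_n>0$ such that
$$\lim_{\e\to0^+}\e^{-\frac2{n+1}}\,V_n(K(\e))=a_n\,\Omega(K)$$
for every $K\in\Kn$ with interior points.
\end{theorem}

\begin{theorem}[\cite{BL}; see also \cite{Barany}]\label{covering}
There is a constant $b_n>0$ with the following property. If $K\in\Kn$ has interior points and $\e>0$ is sufficiently small, then $K(\e)$ is covered by caps $C_1,\dots,C_m$ of $K$ with
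$$V_n(C_i)\le b_n\,\e\qquad\text{and}\qquad m\le b_n\,V_n(K(\e))/\e.$$
\end{theorem}

\noindent
The bound on $m$ comes from the $m$ pairwise disjoint subsets of $K(\e)$, each of volume at least $\e/b_n$, that are provided in \cite{BL}.

Vitali's covering theorem is used in the following form.

\begin{theorem}[\cite{Falconer}, Theorem 1.10]\label{vitali}
Let $X\subset\Rn$ be $\cH^d$ measurable. Consider a family of closed sets such that every point of $X$ lies in members of arbitrarily small positive diameter. Then the family contains countably many pairwise disjoint sets $C_i$ such that $\sum_i(\diam C_i)^d=\infty$ or $\cH^d(X\setminus\bigcup_iC_i)=0$.
\end{theorem}

\section{Valuations on Convex Bodies}

We recall two results on polytopes and prove a lemma on the replacement of caps. All valuations are set to be zero on the empty set. A valuation is \emph{simple} if it vanishes on bodies without interior points.

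\begin{theorem}[\cite{LR17}]\label{polytopes}
If $\oZ:\Pn\to\R$ is an invariant valuation, then there are $c_0\in\R$ and an additive function $\xi:[0,\infty)\to\R$ such that $\oZ(P)=c_0+\xi(V_n(P))$ for every $P\in\Pn$.
\end{theorem}

Every real valuation on $\Pn$ extends to a linear functional on the span of the indicator functions of polytopes (see \cite[Section 6.2]{Schneider}). Applied to the valuation $P\mapsto\oZ(K\cap P)$, this gives the following statement.

\begin{lemma}\label{extension}
Let $\oZ:\Kn\to\R$ be a valuation and $K\in\Kn$. There is a linear functional $\Lambda_K$ on the span of $\{\one_P:P\in\Pn\}$ such that $\Lambda_K(\one_P)=\oZ(K\cap P)$ for every $P\in\Pn$.
\end{lemma}

\begin{lemma}\label{graft}
Let $C_i=L\cap H_i^+$, $i=1,\dots,m$, be pairwise disjoint caps of $L\in\Kn$ with bases $F_i$, and let $M_i\in\Kn$ satisfy $F_i\subseteq M_i\subseteq C_i$. Set $L_0=L\cap H_1^-\cap\dots\cap H_m^-$. Then $L'=L_0\cup M_1\cup\dots\cup M_m$ is a convex body and
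$$\oZ(L')=\oZ(L_0)+\sum_{i=1}^m\big(\oZ(M_i)-\oZ(F_i)\big)$$
for every valuation $\oZ:\Kn\to\R$.
\end{lemma}

\begin{proof}
Put $L_k=L_0\cup M_1\cup\dots\cup M_k$ and assume that $L_{k-1}$ is convex. Since the caps are disjoint, $F_k\subseteq L_{k-1}\subseteq L\cap H_k^-$. Hence $L_{k-1}\cap M_k=F_k$. A segment that joins a point of $L_{k-1}$ to a point of $M_k$ lies in $L$ and meets $H_k$, so it meets $F_k$. Therefore $L_k$ is convex and $\oZ(L_k)=\oZ(L_{k-1})+\oZ(M_k)-\oZ(F_k)$. The claim follows by induction.
\end{proof}

\section{Baire-Two Valuations}

In this section we discuss the functionals in Theorem \ref{two}. Note that $\oZ_v(K)=\sum_{E\in\cE_v}\Omega(E,\partial K)$, where $\partial K$ is the boundary in $\Rn$.

\begin{lemma}\label{single}
For $E\in\cE_v$, the map $K\mapsto\Omega(E,\partial K)$ is a valuation. The map $(K,E)\mapsto\Omega(E,\partial K)$ is upper semicontinuous on $\Kn\times\cE_v$.
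\end{lemma}

\begin{proof}
Let $K,L,K\cup L\in\Kn$. If $K\cap L$ has an interior point, then radial functions with respect to this point show that $\inter(K\cup L)=\inter K\cup\inter L$. Otherwise $K\cap L$ lies in a hyperplane, and the same equality holds outside this hyperplane, because $K$ and $L$ are closed. Since $\inter(K\cap L)=\inter K\cap\inter L$ and $\one_{\partial K}=\one_K-\one_{\inter K}$, we obtain
$$\one_{\partial(K\cup L)}+\one_{\partial(K\cap L)}=\one_{\partial K}+\one_{\partial L}$$
outside a hyperplane. Integration with respect to $\Omega(E,\cdot)$ gives the valuation property.

Now let $K_j\to K$ and $E_j\to E$. Choose equi-affine maps $\phi_j$ that converge to the identity and satisfy $\phi_jE_j=E$. Then $\Omega(E_j,\partial K_j)=\Omega(E,\partial(\phi_jK_j))$ and $\phi_jK_j\to K$. Every neighborhood of $\partial K$ contains $\partial(\phi_jK_j)$ for large $j$. Hence $\limsup_j\Omega(E_j,\partial K_j)\le\Omega(E,\partial K)$.
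\end{proof}

\subsection{Proof of Theorem \ref{two}}

By \eqref{agree}, we have $\Omega(E,\partial K)=\Omega(K,\partial E)$; both sides vanish if $K$ has no interior points. The boundaries of distinct ellipsoids meet in $\cH^d$ null sets, so $0\le\oZ_v\le\Omega$. By Lemma \ref{single}, $\oZ_v$ is a valuation. It is invariant, since equi-affine maps permute $\cE_v$.

For $m\ge1$, let $\oZ_{v,m}(K)$ be the maximum of $\sum_{i=1}^k\Omega(E_i,\partial K)$ over all $0\le k\le m$ and all $E_1,\dots,E_k\in\cE_v$ that are contained in $mB^n$ and have mutual distances at least $1/m$. For each $k$, these tuples form a compact set. Hence $\oZ_{v,m}$ is upper semicontinuous by Lemma \ref{single}. As $m\to\infty$, these functionals increase to $\oZ_v$, which is therefore Baire-two.

Finally, for an ellipsoid $E$ with interior points, $\oZ_v(E)$ equals $\Omega(E)$ if $V_n(E)=v$ and is zero otherwise. In a linear relation between $V_0$, $V_n$, $\Omega$ and $\oZ_{v_1},\dots,\oZ_{v_k}$, evaluation on polytopes shows that the first two coefficients vanish. Evaluation on a ball with volume different from all $v_i$, and then on balls of volume $v_i$, shows that the others vanish. \qed

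\section{The Cone Growth Function}

This section contains the proof of Theorem \ref{bounded}. We call an invariant valuation on $\Kn$ \emph{reduced} if it vanishes on polytopes and is bounded on some non-empty open set.

\begin{lemma}\label{reduced}
If an invariant valuation $\oZ:\Kn\to\R$ is bounded on a non-empty open set, then $\oZ-c_0V_0-c_nV_n$ is reduced for suitable $c_0,c_n\in\R$.
\end{lemma}

\begin{proof}
The open set contains a polytope $P$ with interior points, and it contains $sP$ for $s$ close to $1$. So the additive function in Theorem \ref{polytopes} is bounded on an interval and hence linear. The claim follows, since $V_n$ is locally bounded.
\end{proof}

For a reduced valuation $\oZ$, define its \emph{cone growth function} $\psi:(0,\infty)\to[0,\infty]$ by
$$\psi(v)=\sup\{|\oZ(M)|: M\text{ is a tip in a simplex of volume }v\}.$$
By the remarks on tips in Section 1, the function $\psi$ is increasing, and it suffices to take the supremum over the tips in any one simplex of volume $v$ with a distinguished facet.

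First, we show that $\psi$ controls $\oZ$.

\begin{lemma}\label{reduction}
There are constants $N,\gamma>0$, depending only on $n$, such that every reduced valuation satisfies
$$|\oZ(K)|\le N\,\psi(\gamma V_n(K))$$
for every $K\in\Kn$ with interior points.
\end{lemma}

\begin{proof}
Let $W=[-n,n]^n$ and fix a polytope $P_0\subset B^n$ that contains $\frac12B^n$ in its interior. We first construct an identity
\begin{equation}\label{identity}
\one_W=\one_{P_0}+\sum_{j=1}^N\pm\one_{R_j},
\end{equation}
where each $R_j$ is a polytope and a tip in a simplex whose distinguished facet lies in $\frac12B^n$.

Let $X$ be the closure of $W\setminus P_0$. For $p\in X$, choose a simplex with apex $2p$ whose distinguished facet lies in $p^\perp\cap\frac12B^n$ and has the origin in its relative interior. This simplex contains $p$ in its interior. By compactness, there are finitely many such simplices $S_1,\dots,S_k$ and $\lambda>0$ such that every subset of $X$ of diameter at most $\lambda$ lies in one of them.

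Let $x,x'\in X$ be distinct with $|x|\le|x'|$. Since $|x'|>\frac12$, a hyperplane orthogonal to $x'$ strictly separates $x'$ from both $x$ and $\frac12B^n$. The pairs in $X\times X$ at distance at least $\lambda$ form a compact set. Hence there are closed halfspaces $G_1,\dots,G_m$, all containing $\frac12B^n$, such that for each such pair some $G_i$ contains exactly one of the two points. We include among the $G_i$ the halfspaces that define $P_0$. Then $W\setminus P_0$ is a disjoint union of sets of the form
$$A_I=W\cap\bigcap_{i\notin I}G_i\cap\bigcap_{i\in I}(\Rn\setminus G_i),\qquad I\subseteq\{1,\dots,m\}.$$
Each set in this union has diameter at most $\lambda$ and so lies in some $S_l$. Therefore
$$\one_{A_I}=\one_{W\cap S_l}\,\prod_{i\notin I}\one_{G_i}\,\prod_{i\in I}(1-\one_{G_i}).$$
After expanding, every term is, up to sign, the indicator function of the intersection of $W\cap S_l$ with some of the $G_i$. This intersection is a tip in $S_l$, which proves \eqref{identity}.

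By John's theorem, there is an invertible affine map $\phi$ with $\phi B^n\subseteq K\subseteq\phi(nB^n)$. We transform \eqref{identity} by $\phi$ and apply Lemma \ref{extension}. Since $K\subseteq\phi W$ and $K\cap\phi P_0=\phi P_0$ is a polytope, this gives
$$\oZ(K)=\sum_{j=1}^N\pm\oZ(K\cap\phi R_j).$$
Each $K\cap\phi R_j$ is a tip in one of the simplices $\phi S_l$, and $V_n(\phi S_l)\le V_n(S_l)V_n(K)/V_n(B^n)$. Thus we may take $\gamma=\max_lV_n(S_l)/V_n(B^n)$.
\end{proof}

Next, we bound the cone growth function itself.

\begin{lemma}\label{finite}
If $\oZ$ is reduced, then $\psi(v_0)<\infty$ for some $v_0>0$.
\end{lemma}

\begin{proof}
Let $\oZ$ be bounded on the non-empty open set $\cU$. This set contains an $n$-dimensional simple polytope $P$. A hyperplane $H$ close to a vertex of $P$ cuts off a cap $S=P\cap H^+$ that is a simplex with distinguished facet $P\cap H$. We choose $S$ so small that every convex body between $P\cap H^-$ and $P$ belongs to $\cU$. If $M$ is a tip in $S$, then $(P\cap H^-)\cup M\in\cU$, and $\oZ((P\cap H^-)\cup M)=\oZ(M)$ by Lemma \ref{graft}. Hence $\psi(V_n(S))<\infty$.
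\end{proof}

\begin{lemma}\label{growth}
If $\oZ$ is reduced, then there are $c_1,v_1>0$ such that $\psi(v)\le c_1v^q$ for $0<v\le v_1$.
\end{lemma}

\begin{proof}
Let $w_0,\dots,w_d\in\R^d$ be unit vectors that form a regular simplex centered at the origin. Set $T=\{y: w_i\cdot y\le\frac12\text{ for all }i\}$ and note that $T\subseteq\frac d2B^d$. For $p\in\R^d$, consider the affine function
$$a_p(y)=\tfrac12\big(|y|^2-|y-p|^2\big).$$
For $r>0$, we have
$$\max_i a_{p+rw_i}(y)=a_p(y)+\tfrac r2\,\ell_T(y-p)-\tfrac12r^2.$$
So this maximum is a sheared and translated cone function, and
$$S_p=\{(y,t):\max_ia_{p+rw_i}(y)\le t\le a_p(y)\}$$
is a simplex that projects onto $p+rT$. Its volume is $\alpha r^{n+1}$, where $\alpha=V_d(T)/(2n)$. We distinguish its facet in the graph of $a_p$.

Let $v_0$ be as in Lemma \ref{finite}. Fix a simplex $S$ of volume at most $v_0$ that contains the origin in its interior and whose distinguished facet $F$ lies in $\{t\ge\frac12|y|^2\}$. For example, take $F=\sigma T\times\{\sigma\}$ and the apex $(0,-\sigma)$ with small $\sigma>0$. There is $\rho>0$ such that $S_p\subset\inter S$ whenever $|p|\le\rho$ and $r\le\rho$. For $0<r\le\rho$, the set
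$$G=2nr\,\mathbb Z^d\cap\rho B^d$$
has at least $\beta r^{-d}$ elements, where $\beta>0$ does not depend on $r$. Define
$$P=\{(y,t)\in S: t\ge a_{p+rw_i}(y)\text{ for all }p\in G\text{ and all }i\}.$$
This polytope contains $F$, since $a_p(y)\le\frac12|y|^2$ for all $p$ and $y$.

Let $p,p'\in G$ be distinct and $y\in p+rT$. For all $i$ and $j$,
$$|y-p-rw_i|\le\tfrac{n+1}2\,r\le2nr-\tfrac{n+1}2\,r\le|y-p'-rw_j|,$$
and therefore $a_{p'+rw_j}(y)\le a_{p+rw_i}(y)$. It follows that
$$S_p=P\cap\{(y,t):t\le a_p(y)\}$$
for $p\in G$. Thus the simplices $S_p$, $p\in G$, are caps of $P$ whose bases are their distinguished facets. They are pairwise disjoint, since their projections are, and they do not meet $F$.

Let $M$ be a tip in a simplex of volume $\alpha r^{n+1}$. By Lemma \ref{graft}, we may replace every cap $S_p$ by an equi-affine image of $M$. The resulting body $P'$ is a tip in $S$. Since $\oZ$ is invariant and vanishes on polytopes, $\oZ(P')=|G|\oZ(M)$. Hence
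$$\psi(\alpha r^{n+1})\le\beta^{-1}\psi(v_0)\,r^{n-1}$$
for $0<r\le\rho$, which is the assertion.
\end{proof}

\begin{lemma}\label{small}
Every reduced valuation $\oZ$ is simple, and there are $c_2,v_2>0$ such that
\begin{equation}\label{volbound}
|\oZ(K)|\le c_2V_n(K)^q
\end{equation}
for every $K\in\Kn$ with $V_n(K)\le v_2$.
\end{lemma}

\begin{proof}
For bodies with interior points, \eqref{volbound} follows from Lemmas \ref{reduction} and \ref{growth}. Let $\dim K<n$ and let $e$ be a unit vector orthogonal to the affine hull of $K$. For $s>0$,
$$\oZ(K)=\oZ(K+[0,se])+\oZ(K+[-se,0])-\oZ(K+[-se,se]).$$
If $\dim K=n-1$, the right side tends to zero as $s\to0$, so $\oZ(K)=0$. For smaller dimensions, the same identity gives $\oZ(K)=0$ by downward induction.
\end{proof}

\subsection{Proof of Theorem \ref{bounded}}

By Lemma \ref{reduced}, we may assume that $\oZ$ is reduced. By Lemma \ref{small}, it suffices to consider bodies $K$ with interior points. For small $\e>0$, let $C_i=K\cap H_i^+$, $i=1,\dots,m$, be the caps from Theorem \ref{covering}. Put $K_0=K$ and $K_i=K_{i-1}\cap H_i^-$. Since $\oZ$ is simple,
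$$\oZ(K)=\oZ(K_m)+\sum_{i=1}^m\oZ(K_{i-1}\cap H_i^+).$$

We claim that $\oZ(K_m)=0$. This is clear if $K_m$ has no interior points. Otherwise, the convex set $\bigcap_i\inter H_i^-$ meets the interior of $K$. It does not meet $\partial K$, which is covered by the caps. Hence it lies in $K$, and $K_m$ is a polytope.

Since $K_{i-1}\cap H_i^+\subseteq C_i$ and $q-1=-\frac2{n+1}$, we obtain from \eqref{volbound} that
$$|\oZ(K)|\le c_2\,m\,(b_n\e)^q\le c_2\,b_n^{1+q}\,\e^{-\frac2{n+1}}\,V_n(K(\e))$$
for all small $\e>0$. By Theorem \ref{floating}, the right side converges to $c_2\,b_n^{1+q}a_n\,\Omega(K)$ as $\e\to0$. \qed

\section{Classification of Baire-One Valuations}

We turn to the proof of Theorem \ref{main}. In the following lemmas, $\oZ$ is a reduced valuation. By the previous section, it is simple and satisfies $|\oZ|\le c\,\Omega$ for some $c\ge0$.

\begin{lemma}[\bf and Definition]\label{measure}
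For every $K\in\Kn$, there is a unique finite signed Borel measure $\oZ(K,\cdot)$ on $\Rn$ such that
$$\oZ(K,P)=\oZ(K\cap P)$$
for every $P\in\Pn$. It has a density $g_K$ with respect to $\Omega(K,\cdot)$ with $|g_K|\le c$. Moreover, $\oZ(\phi K,\phi\,\omega)=\oZ(K,\omega)$ for equi-affine maps $\phi$ and Borel sets $\omega$, and $\oZ(K,U)=\oZ(L,U)$ if $U$ is open and $K\cap U=L\cap U$.
\end{lemma}

\begin{proof}
Let $f$ be a linear combination of indicator functions of polytopes. Up to a linear combination of indicator functions of lower dimensional polytopes, $f=\sum_js_j\one_{P_j}$ with $n$-dimensional polytopes $P_j$ whose interiors are pairwise disjoint. Since $\oZ$ is simple and $\Omega(K,\cdot)$ vanishes on hyperplanes, Lemma \ref{extension} and \eqref{local} give
$$|\Lambda_K(f)|\le\sum_j|s_j|\,|\oZ(K\cap P_j)|\le c\sum_j|s_j|\,\Omega(K,P_j)=c\int|f|\d\Omega(K,\cdot).$$
Hence $\Lambda_K$ extends to a linear functional of norm at most $c$ on $L^1(\Omega(K,\cdot))$, and it is represented by a Borel function $g_K$ with $|g_K|\le c$. Uniqueness and the transformation rule hold because a finite signed measure is determined by its values on polytopes. For the last statement, write $U$ as a countable union of cubes with pairwise disjoint interiors.
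\end{proof}

Let $K$ have interior points. We call $x\in\partial K$ a \emph{good point} of $K$ if $x$ is normal, $\kappa(K,x)>0$, and
\begin{equation}\label{lebesgue}
\int_{\partial K\cap(x+rB^n)}|f-f(x)|\d\cH^d=o(r^d)\qquad\text{as }r\to0
\end{equation}
holds for $f=\kappa(K,\cdot)^{1/(n+1)}$ and for $f=g_K\,\kappa(K,\cdot)^{1/(n+1)}$. By the theorems of Aleksandrov and Lebesgue, $\Omega(K,\cdot)$ is concentrated on the good points.

\begin{lemma}\label{form}
Let $x$ be a good point of $K$ and $\lambda>0$. There is an equi-affine map $\phi$ with $\phi x=0$ such that $\phi K$ coincides near the origin with the epigraph of a convex function $u$ with $u(y)=\frac\lambda2|y|^2+o(|y|^2)$. If $\Gamma(D)$ denotes the graph of $u$ over $D$, then
\begin{equation}\label{asymptotic}
\begin{aligned}
\Omega(\phi K,\Gamma(D))&=\lambda^q\,V_d(D)+o(r^d),\\
\oZ(\phi K,\Gamma(D))&=g_K(x)\,\lambda^q\,V_d(D)+o(r^d)
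\end{aligned}
\end{equation}
as $r\to0$, uniformly for Borel sets $D\subseteq2rB^d$.
\end{lemma}

\begin{proof}
First apply a proper rigid motion to obtain \eqref{normal} with $Q$ positive definite. The subgradients of $u$ tend to zero at the origin, so the area element of the graph tends to $1$. By \eqref{lebesgue}, the formulas \eqref{asymptotic} hold in these coordinates with $(\det Q)^{1/(n+1)}$ in place of $\lambda^q$, uniformly for $D$ in any fixed multiple of $rB^d$.

Next apply the equi-affine map $(y,t)\mapsto(Ay,t/\det A)$ with $A=sQ^{1/2}$ and $s>0$. It replaces $Q$ by $s^{-2}(\det A)^{-1}$ times the identity, and we choose $s$ such that this factor is $\lambda$. Taking determinants gives $\lambda^q=(\det Q)^{1/(n+1)}/\det A$. The map multiplies $V_d(D)$ by $\det A$ and preserves both measures, so \eqref{asymptotic} follows.
\end{proof}

A \emph{cap at} a good point $x$ is a cap that contains $x$ and is cut off by a hyperplane parallel to, and distinct from, the tangent hyperplane at $x$. These caps shrink to $\{x\}$ as their height tends to zero. The next lemma replaces such a cap of one body by a slightly flatter piece of another body.

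\begin{lemma}\label{replace}
Let $a=g_K(x_0)$ for a good point $x_0$ of $K$. Let $x$ be a good point of $L$ and $\e>0$. For every sufficiently small cap $C$ of $L$ at $x$, with base $F$, there is $M\in\Kn$ with $F\subseteq M\subseteq C$ such that
$$|\Omega(M)-\Omega(C)|\le\e\,\Omega(C)\qquad\text{and}\qquad|\oZ(M)-a\,\Omega(C)|\le\e\,\Omega(C).$$
\end{lemma}

\begin{proof}
Let $0<\eta<1$. We apply Lemma \ref{form} to both bodies. So we may assume that $x=x_0=0$ and that, near the origin, $L$ and $K$ are the epigraphs of
$$u(y)=\tfrac12|y|^2+o(|y|^2)\qquad\text{and}\qquad w(y)=\tfrac{1-\eta}2|y|^2+o(|y|^2).$$
For small $r>0$, set $C=L\cap\{t\le\frac12r^2\}$ and $D=\{u\le\frac12r^2\}$. Then $F=D\times\{\frac12r^2\}$, and $D$ lies between two centered balls of radii $(1+o(1))r$. Let $K_r$ be the vertical translate of $K$ that is described by
$$w_r=w+\tfrac12\eta(1-\eta)r^2,$$
and put $M=C\cap K_r$. On $D$, we have $w_r\le\frac12(1-\eta^2+o(1))r^2<\frac12r^2$ for small $r$. Hence $F\subseteq M$.

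Let $D'=\{y:|y|<(1-\eta)r\}$. For small $r$, we have $D'\subseteq D$ and, on $D'$,
$$w_r-u=\tfrac\eta2\big((1-\eta)r^2-|y|^2\big)+o(r^2)\ge\tfrac12\eta^2(1-\eta)r^2+o(r^2)>0.$$
Consider the sets
$$U=D'\times(-\infty,\tfrac12r^2),\qquad U'=(D\setminus D')\times(-\infty,\tfrac12r^2).$$
The set $U$ is open and $M\cap U=K_r\cap U$. Write $b=V_d(rB^d)$. By Lemma \ref{measure} and \eqref{asymptotic},
\begin{align*}
\Omega(C)&=(1+o(1))\,b,\\
\Omega(M,U)&=\big((1-\eta)^{q+d}+o(1)\big)\,b,\\
\oZ(M,U)&=\big(a\,(1-\eta)^{q+d}+o(1)\big)\,b.
\end{align*}
By \eqref{local} and \eqref{asymptotic},
$$\Omega(M,U')\le\Omega(L,U')+\Omega(K_r,U')\le\big(2-2(1-\eta)^d+o(1)\big)\,b,$$
and $|\oZ(M,U')|\le c\,\Omega(M,U')$. The remaining part of $M$ is $F$, which is a null set for both measures. The claim follows by choosing first $\eta$ and then $r$ sufficiently small.
\end{proof}

\begin{lemma}\label{approximate}
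Let $a=g_K(x_0)$ for a good point $x_0$ of $K$. For every $L\in\Kn$ with $\Omega(L)>0$, there are $L_j\in\Kn$ such that
$$L_j\to L,\qquad\Omega(L_j)\to\Omega(L),\qquad\oZ(L_j)\to a\,\Omega(L).$$
\end{lemma}

\begin{proof}
Let $0<\e<\Omega(L)$. Denote by $X_k$ the set of good points of $L$ at which all eigenvalues of the matrix $Q$ in \eqref{normal} lie in $[1/k,k]$. These measurable sets increase to the set of all good points, so we can fix $k$ with $\Omega(L,\partial L\setminus X_k)<\e$. By \eqref{normal}, there is $\theta>0$, depending only on $k$ and $n$, such that every sufficiently small cap $C$ at a point of $X_k$ satisfies
\begin{equation}\label{regular}
\cH^d(C\cap\partial L)\ge\theta\,(\diam C)^d.
\end{equation}

We apply Theorem \ref{vitali} to the family of caps at points of $X_k$ that have diameter less than $\e$ and satisfy both \eqref{regular} and the conclusion of Lemma \ref{replace}. For pairwise disjoint caps in this family, $\sum_i(\diam C_i)^d\le\cH^d(\partial L)/\theta<\infty$. Hence countably many disjoint ones cover $\cH^d$ almost all of $X_k$. Among them there are finitely many, $C_1,\dots,C_m$, such that
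$$\Omega(L)-\sum_{i=1}^m\Omega(C_i)<\e.$$

Let $M_i\subseteq C_i$ be the bodies from Lemma \ref{replace}, and define $L_0$ and $L'$ as in Lemma \ref{graft}. That lemma, applied with $C_i$ in place of $M_i$, shows that the left side of the last inequality is $\Omega(L_0)$. Since $L'$ contains the bases of the caps, $\delta(L,L')\le\e$. Since $\Omega$ and $\oZ$ are simple and $|a|\le c$, Lemma \ref{graft} also gives
\begin{align*}
|\Omega(L')-\Omega(L)|&\le\sum_{i=1}^m|\Omega(M_i)-\Omega(C_i)|\le\e\,\Omega(L),\\
|\oZ(L')-a\,\Omega(L)|&\le|\oZ(L_0)-a\,\Omega(L_0)|+\sum_{i=1}^m|\oZ(M_i)-a\,\Omega(C_i)|\le2c\,\e+\e\,\Omega(L).
\end{align*}
Letting $\e$ tend to zero, we obtain the required sequence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The invariant valuations $V_0$ and $V_n$ are continuous, and $\Omega$ is upper semicontinuous. Hence their linear combinations are Baire-one.

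Now let $\oZ$ be a Baire-one invariant valuation. It has a point of continuity and is therefore bounded on a non-empty open set. By Lemma \ref{reduced}, after subtracting $c_0V_0+c_nV_n$, we may assume that $\oZ$ is reduced. The set
$$\cX=\{L\in\Kn:1<\Omega(L)<2\}$$
contains a ball, and its closure $\overline{\cX}$ is complete. The restriction of $\oZ$ to $\overline{\cX}$ is Baire-one, so it is continuous at some $L\in\overline{\cX}$. Choose $L_j\in\cX$ with $L_j\to L$. After passing to a subsequence, $\Omega(L_j)$ converges to some $s\in[1,2]$.

Let $x$ be a good point of an arbitrary body $K$. By Lemma \ref{approximate}, there are $L_j'\in\cX$ with
$$\delta(L_j',L_j)<\tfrac1j\qquad\text{and}\qquad|\oZ(L_j')-g_K(x)\,\Omega(L_j)|<\tfrac1j.$$
Then $L_j'\to L$ in $\overline{\cX}$, and continuity at $L$ yields $\oZ(L)=g_K(x)\,s$. Thus $g_K(x)=\oZ(L)/s$ depends neither on $K$ nor on $x$. Since $\Omega(K,\cdot)$ is concentrated on the good points, Lemma \ref{measure} gives
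$$\oZ(K)=\int g_K\d\Omega(K,\cdot)=\frac{\oZ(L)}s\,\Omega(K)$$
for every $K\in\Kn$. \qed

\end{document}
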